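\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\newcommand{\E}{{\bf E}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\wh}{\widehat}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem*{thma}{Theorem A}
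\newtheorem*{thmb}{Theorem B}

\title{Random walks in Euclidean space on finer scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Move a point of $\R^d$ by $l$ independent, identically distributed random isometries.
Varj\'u described the law of the resulting point on scales down to $e^{-cl^{1/4}}$, assuming that the rotation group is semi-simple.
We reach the scale $e^{-l^{\beta}}$ with an explicit $\beta>1/2$; in dimensions $3$ and $4$, every $\beta<3/5$ is allowed.
No spectral gap or arithmetic hypothesis is made.
We also relax the condition on the rotation group to one that cannot be relaxed further.
The main step is a new lower bound for spectral gaps in compact semi-simple Lie groups, valid for all dense generating sets.
\end{abstract}

\maketitle

\section{Introduction}\label{sc_intro}

Fix a probability measure $\mu$ on the isometry group of $\R^d$, and draw $X_1,X_2,\ldots$ from it independently.
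The {\em random walk} with starting point $x_0\in\R^d$ is
\[
Y_l=X_l\cdots X_1(x_0).
\]
We ask for the smallest scale on which the law of $Y_l$ still looks Gaussian.

The subject begins with a question of Arnold and Krylov \cite{AK}.
Tutubalin \cite{Tut} proved a Central Limit Theorem, which concerns the scale $\sqrt l$.
On scale $1$, Ka\v zdan \cite{Kaz} and Guivarc'h \cite{Gui} treated the plane, and Varj\'u \cite{Var} proved a Local Limit Theorem in every dimension.

The main theorem of the last paper \cite[Theorem 3]{Var} goes down to the scale $e^{-cl^{1/4}}$ under a semi-simplicity condition called $(SSR)$.
As explained there, the estimates of \cite{Var-compact} give a better exponent than $1/4$ for many rotation groups, but it is always less than $1/3$.
Lindenstrauss and Varj\'u \cite{LV} reached $e^{-cl}$, which is optimal for finitely supported $\mu$, provided that the rotation part of $\mu$ has a spectral gap on $L^2(\SO(d))$.
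Their key estimate was given a simpler proof by Boutonnet and Ioana \cite{BI}.
The gap is known for dense generators with algebraic entries \cite{BG,BdS}, but it is open in general.
Small scales in the plane were recently studied by Drogin and Hern\'andez \cite{DH}, under Diophantine or algebraic conditions on the angles.

Our results need no assumption of this kind.
Write $H$ for the closed subgroup of ${\rm O}(d)$ generated by the rotation parts of the elements of $\supp\mu$, and $H^\circ$ for its identity component.
The group $G=[H^\circ,H^\circ]$ is compact, connected and semi-simple.
We use two conditions.
\begin{itemize}
\item[$(I)$] (``Irreducible'') No proper affine subspace of $\R^d$ is invariant under $\supp\mu$.
\item[$(R)$] (``Rotations'') The group $G$ fixes no non-zero vector of $\R^d$.
\end{itemize}
Let $D$ be the largest number of roots of a simple factor of $G$, that is, the largest value of dimension minus rank.
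If $(R)$ holds and $d$ is $3$ or $4$, then $D=2$.

\begin{thm}\label{th_main}
Suppose that $\mu$ satisfies $(I)$ and $(R)$, and that $\E|X_1(0)|^\alpha<\infty$ for some $2<\alpha\le4$.
Let
\[
0<\beta<\frac{D+1}{2D+1}.
\]
Then there are a point $y_0\in\R^d$, a non-degenerate centered Gaussian vector $Z$ and an odd polynomial $P$ of degree at most $3$, such that for all $l\ge1$, $x_0\in\R^d$ and $f\in C_c^\infty(\R^d)$,
\begin{align}
\E[f(Y_l)]&=\E\big[f(y_0+\sqrt l Z)(1+l^{-1/2}P(Z))\big]\nonumber\\
&\quad+O\big(l^{-\frac{d+\alpha-2}{2}}+|x_0|^2l^{-\frac{d+2}{2}}\big)\|f\|_1
+O(e^{-l^\beta})\|f\|_{W^{2,(d+1)/2}}.\label{eq_main}
\end{align}
The implied constants depend only on $\mu$, $\alpha$ and $\beta$.
We can take $P=0$ if $\alpha\le3$, if $\mu$ is symmetric, or if $H$ preserves no non-zero cubic form.
\end{thm}

Here $\|f\|_{W^{2,(d+1)/2}}^2=\int|\wh f(\xi)|^2(1+|\xi|)^{d+1}d\xi$.
For a bump function of integral $1$ and radius $r<1$, this norm is $O(r^{-d-1/2})$.
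As $\beta$ ranges over an open interval, the theorem therefore describes the law of $Y_l$ on all scales $r\ge e^{-l^\beta}$.
We can always take $\beta>1/2$, and we can take any $\beta<3/5$ when $d\le4$.

Theorem \ref{th_main} contains \cite[Theorem 3]{Var}.
Indeed, $(SSR)$ asks that a certain connected subgroup of $H$ be semi-simple and have no fixed vector, and such a subgroup lies in $G$.
If $(I)$ fails, then the walk keeps a constant distance from a proper affine subspace, so it is degenerate in the sense of \cite{Var}.
Omitting $P$ costs $O(l^{-(d+1)/2})\|f\|_1$, and the evenness condition $(E)$ of \cite{Var} excludes invariant cubic forms.

Condition $(R)$ also admits groups like ${\rm U}(n)$ acting on $\C^n$, $n\ge2$.
It is exactly what is needed from $H$.

\begin{prp}\label{pr_sharp}
Let $H$ be a closed subgroup of ${\rm O}(d)$ such that $[H^\circ,H^\circ]$ fixes a non-zero vector.
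Then there is a finitely supported $\mu$ with rotation group $H$ that satisfies $(I)$, and for which \eqref{eq_main} fails for every $\beta>0$ and every choice of $y_0,Z,P$.
\end{prp}

Most of our work goes into the following estimate for compact groups.

\begin{thm}\label{th_gap}
Let $G$ be a compact connected semi-simple Lie group, define $D$ as above, and let $A>D/(D+1)$.
Suppose that $g_1,\ldots,g_k$ generate a dense subgroup of $G$.
Then there is $c>0$ such that
\[
\sum_{i=1}^k\|\pi(g_i)\f-\f\|^2\ge\frac{c}{\log^A(|\zeta|+2)}\|\f\|^2
\]
for every vector $\f$ in every irreducible unitary representation $\pi$ of highest weight $\zeta\ne0$.
The same $c$ works for all tuples in a neighborhood of $(g_1,\ldots,g_k)$.
\end{thm}

In \cite{Var-compact}, such a bound is proved with an exponent $1<A\le2$ depending on $G$.
For $\SO(3)$ that exponent is $2$, while we can take any $A>2/3$.
A second gain comes from the passage to isometries: we obtain $\beta=1/(A+1)$, where the argument of \cite{Var} gives $1/(A+2)$.

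We expect \eqref{eq_main} to hold with $e^{-cl}$ in place of $e^{-l^\beta}$, but we do not prove this.
The number $D$ enters at a single point, the Diophantine bound $\exp(-Cn^{D+1})$ of Proposition \ref{pr_dioph}.
If $n^{D+1}$ could be replaced by $n^{1+\e}$ there for all $\e>0$, then our proof would give every $\beta<1$.

\section{Notation and outline}\label{sc_nota}

We write an isometry as $\g(x)=v(\g)+\theta(\g)x$, and we put $e(t)=e^{-2\pi it}$.
Let $\nu_l$ be the law of $Y_l$ and $\wh\nu_l(\xi)=\int e(\langle\xi,x\rangle)d\nu_l(x)$.
Then $\wh\nu_l=S^l\wh\nu_0$, where
\[
S\f(\xi)=\int e(\langle\xi,v(\g)\rangle)\f(\theta(\g)^{-1}\xi)d\mu(\g).
\]
This operator acts separately on each orbit of $H$.
For $\xi\in\R^d$, define a unitary representation of $\R^d\rtimes H$ on $L^2(H)$ by
\be\label{eq_rho}
\rho_\xi(\g)\f(x)=e(\langle x\xi,v(\g)\rangle)\f(\theta(\g)^{-1}x),
\ee
and let $S_\xi=\int\rho_\xi\,d\mu$.
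For a function $\f$ on $\R^d$, put $\f^\xi(x)=\f(x\xi)$ for $x\in H$, and $\|\f\|_\xi=\|\f^\xi\|_2$.
Then $(S\f)^\xi=S_\xi\f^\xi$.
Haar measures of compact groups have mass $1$.

Let $\fg=\fg_1\oplus\dots\oplus\fg_s$ be the decomposition of the Lie algebra of $G$ into simple ideals, with minus the Killing form as inner product.
We regard weights as elements of $\fg$, and abbreviate $\Ad(y)\zeta$ to $y\zeta$.
For an irreducible representation $\pi$ of highest weight $\zeta=(\zeta_1,\ldots,\zeta_s)$, set
\[
N_a(\pi)=|\zeta_a|,\qquad m_a(\pi)=\log(1+N_a(\pi)),\qquad m(\pi)=\max_a m_a(\pi).
\]
The derived representation is also denoted by $\pi$.
We have $\|\pi(X)\|\le N_a|X|$ for $X\in\fg_a$.
If $\sum_X$ runs over an orthonormal basis of $\fg_a$, then the formula for the Casimir eigenvalue gives
\be\label{eq_Casimir}
N_a^2\le\sum_X\|\pi(X)\f\|^2\le N_a^2+CN_a\qquad\text{when }\|\f\|=1.
\ee

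Given a tuple $g=(g_1,\ldots,g_k)$ in $G$, the {\em energy} of a vector in a unitary representation $\pi$ is
\[
\EE(\f)=\sum_i\|\pi(g_i)\f-\f\|^2,
\]
and $\lambda(\pi)$ is the least energy of a unit vector.
For functions on $G$, energy refers to left translations.
Derivatives are taken on the other side:
$R_y\psi(x)=\psi(xy)$ and $X\psi=\frac{d}{dt}R_{\exp tX}\psi|_{t=0}$ for $X\in\fg$, and $\nabla\psi$ is the corresponding gradient.
We use the same $\nabla$, in the directions of $\fg$ only, for functions on $H$.
The Peter--Weyl theorem and \eqref{eq_Casimir} give, for Lipschitz functions on $G$,
\be\label{eq_Poincare}
\Var(\psi)\le\frac{\EE(\psi)}{\min\{\lambda(\sigma):0<\max_aN_a(\sigma)\le R\}}+\frac{\|\nabla\psi\|_2^2}{R^2}.
\ee

For a rectangular matrix $z$, let $\Theta(z)=(zz^*)^{1/2}$.
Then $\|\Theta(z)\|_\HS=\|z\|_\HS$, and by an inequality of Araki and Yamagami \cite{AY},
\be\label{eq_AY}
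\|\Theta(z)-\Theta(z')\|_\HS^2\le2\|z-z'\|_\HS^2.
\ee
Moreover, $\Theta(UzU')=U\Theta(z)U^*$ for unitary $U,U'$.
For a non-zero column vector, $\Theta(z)=zz^*/|z|$.

Section \ref{sc_prelim} prepares the origin and a finite set of generators.
Theorem \ref{th_gap} is proved in Section \ref{sc_gap}.
Starting from one vector of very small energy, we produce such vectors at all lower frequencies.
A tensor product of a few of them is close to a vector whose translates are almost orthogonal.
This is incompatible with the existence of many well separated words in the generators.
Sections \ref{sc_high} and \ref{sc_low} estimate $\wh\nu_l$, and Section \ref{sc_proof} deduces Theorem \ref{th_main}.
Proposition \ref{pr_sharp} is proved in Section \ref{sc_sharp}.

The positive constants $c,C$ may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$.

\section{Choosing the origin and the generators}\label{sc_prelim}

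We assume $(I)$ and $(R)$ in this section.

\begin{lem}\label{lm_origin}
The matrix $\int\theta(\g)d\mu(\g)$ has spectral radius less than $1$.
Hence there is a unique point $y_0$ with $\int\g(y_0)d\mu(\g)=y_0$.
\end{lem}
\begin{proof}
Let $z\in\C^d$ be an eigenvector with an eigenvalue of modulus $1$.
By strict convexity, it is an eigenvector of $\theta(\g)$ for all $\g\in\supp\mu$.
So $H$ acts on $\C z$ by a character, and $G$ fixes the real and imaginary parts of $z$.
This contradicts $(R)$.
\end{proof}

Call a finite tuple in $\R^d\rtimes G$ {\em admissible} if its rotation parts generate a dense subgroup of $G$ and it preserves no proper affine subspace.
Let $\mu_q$ be the law of $(X_{2q}\cdots X_{q+1})^{-1}X_q\cdots X_1$.

\begin{lem}\label{lm_gen}
There are $q\ge1$, a finite tuple $\g$ in $\supp\mu_q$ and words $w_1,\ldots,w_k$, such that $(w_1(\g),\ldots,w_k(\g))$ is admissible, and $\theta(w_i(\g'))\in G$ for all tuples $\g'$ in $\R^d\rtimes H$ close to $\g$.
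\end{lem}
\begin{proof}
Let $\Gamma$ be the group generated by $\supp\mu$, and put
\[
\Gamma_0=\Gamma\cap\theta^{-1}(H^\circ),\qquad\Gamma_1=[\Gamma_0,\Gamma_0],\qquad\Gamma_2=[\Gamma_1,\Gamma_1].
\]
These are normal in $\Gamma$, and $\theta(\Gamma_2)$ is dense in $G$.

Choose a finite set $F\subset\Gamma_2$ for which the closed group generated by $\theta(F)$ has maximal dimension.
Its identity component $N$ is unchanged when $F$ is enlarged.
So $N$ is normal in $G$, and the image of $\Gamma_2$ in $G/N$ is a dense torsion group.
This group is virtually Abelian by the Jordan--Schur theorem, hence $N=G$.

Any two $F$-invariant affine subspaces $W,W'$ meet, since the shortest vector in $W-W'$ is fixed by $G$.
Thus there is a smallest one.
Enlarge $F$ until this subspace has maximal dimension.
It is then the smallest $\Gamma_2$-invariant affine subspace, so it is $\Gamma$-invariant and equals $\R^d$.
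Therefore $F$ is admissible, and so are its conjugates under $\Gamma$.

Write the elements of $F$ as products of commutators of elements of a finite set $F_1\subset\Gamma_1$.
Fix $\g_0\in\supp\mu$.
The elements $\g_0^{-j-1}\g_1\g_0^{j}$, with $\g_1\in\supp\mu$ and $j\in\Z$, generate a normal subgroup of $\Gamma$ with cyclic quotient.
This subgroup contains $F_1$.
After conjugating $F$ and $F_1$ by a power of $\g_0$, we can express $F_1$ by finitely many of these elements with $0\le j<q$ for some $q$.
They lie in $\supp\mu_q$, and we take them as $\g$.
If $\g$ is perturbed, then the rotation parts of $F_1$ stay in the open subgroup $H^\circ$, so those of $F$ stay in $G$.
\end{proof}

\section{Estimates for the rotation part}\label{sc_gap}

In this section we prove Theorem \ref{th_gap}.
A lift of the generators to the universal cover still generates a dense subgroup, so we assume that $G=G_1\times\dots\times G_s$ is simply connected.
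The tuple $g$ ranges over a small neighborhood of the given one, and all constants are uniform in $g$.

For an irreducible $\pi$, fix a unit vector $\f$ with $\EE(\f)=\lambda(\pi)$ and a unit highest weight vector $\f_+$.
Put
\[
f_\pi(x)=(\dim\pi)^{1/2}\langle\pi(x)\f_+,\f\rangle.
\]
For $\eta\in\fg$ and a Lipschitz function $\psi$, define
\[
\delta_a(\psi,\eta)^2=\sum_X\|X\psi-i\langle X,\eta\rangle\psi\|_2^2,
\]
the sum being over an orthonormal basis of $\fg_a$.
We have $\langle\pi(X)\pi(y)\f_+,\pi(y)\f_+\rangle=i\langle X,y\zeta\rangle$.
So Schur's orthogonality relations and \eqref{eq_Casimir} give
\be\label{eq_wave}
\|f_\pi\|_2=1,\qquad\EE(f_\pi)=\lambda(\pi),\qquad\delta_a(R_yf_\pi,y\zeta)^2\le CN_a(\pi)
\ee
for all $y\in G$.

We state three propositions and derive the theorem from them.
Their proofs occupy the rest of the section.

\begin{prp}\label{pr_lower}
For all $\e,\kappa>0$, there is $C_0$ with the following property.
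Let $\pi$ be irreducible, and write $m=m(\pi)$ and $m_a=m_a(\pi)$.
Suppose that $m_a\ge\kappa m$ for all $a$, and that $\|f_\pi\|_1\ge1/4$.
Then for each integer $C_0\le j\le m$, there is an irreducible $\pi_j$ such that
\be\label{eq_bands}
|m_a(\pi_j)-jm_a/m|\le C_0\quad\text{for all }a,
\ee
and $\lambda(\pi_j)\le C_0(m/j)^{1+\e}\lambda(\pi)$.
\end{prp}

\begin{prp}\label{pr_Bessel}
Let $\kappa,C_0>0$, let $m$ be sufficiently large, and let $\kappa m\le m_a\le m_1=m$.
Suppose that for all integers $C_0\le j\le m$, there are irreducible $\pi_j$ satisfying \eqref{eq_bands} and $\lambda(\pi_j)\le E/j$.
Then for every integer $h\ge\log m$, there are a unitary representation $\Pi$ of $G$ and a vector $\psi$ such that
\[
\|\psi\|\ge1/2,\qquad\EE(\psi)\le C(E/h)\log^3m+Cm^{-6},
\]
and
\be\label{eq_Bessel}
\Big\|\sum_{w\in W}b_w\Pi(w)\psi\Big\|^2\le e^{Ch\log^2m}\sum_{w\in W}|b_w|^2
\ee
for all $b_w\in\C$, whenever the $G_1$-coordinates of distinct elements of $W\subset G$ are at least $e^{-m/5}$ apart.
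The constants may depend on $\kappa$ and $C_0$, but not on $E$, $h$ or $m$.
\end{prp}

\begin{prp}\label{pr_dioph}
For every $n\ge1$, there are two words $b_1,b_2$ of length at most $C$ in $g$, such that the $G_1$-coordinate of every non-trivial reduced word of length at most $n$ in $b_1,b_2$ is at distance at least $\exp(-Cn^{D+1})$ from $1$.
\end{prp}

The last step of the next proof plays the size of an almost invariant subspace against the return probability of the free group, in the tradition of \cite{SX,GJS}.

\begin{proof}[Proof of Theorem \ref{th_gap}]
We may assume $A<1$, and we note that $A>2/3$.
We show by induction on $s$ that $\lambda(\pi)\ge c_0m(\pi)^{-A}$ for all non-trivial irreducible $\pi$.
Let $c_1\le1$ be a constant that works for all products of $s-1$ factors, with $c_1=1$ if $s=1$.

Let $c_0\le c_1/8$, and let $\pi$ be a counterexample for which $m=m(\pi)$ is minimal.
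We will reach a contradiction if $m>m_0$, where $m_0$ depends on neither $c_0$ nor $g$.
This is enough.
Indeed, for the finitely many non-trivial $\pi$ with $m(\pi)\le m_0$, the number $\lambda(\pi)$ is continuous in $g$ and positive at the given tuple, so we can shrink $c_0$ and the neighborhood to exclude them.

Order the factors so that $m_1(\pi)=m$, and write $\pi=\sigma_1\otimes\dots\otimes\sigma_s$.
Let $a\ne1$, and let $\pi'$ be the product of the $\sigma_b$ with $b\neq a$.
Suppose that $\dim\sigma_a\le(\dim\pi')/2$.
View the minimizer $\f$ as a matrix with $\dim\pi'$ rows and $\dim\sigma_a$ columns.
Then $\Theta(\f)$ is a unit vector in $\pi'\otimes\overline{\pi'}$ of energy at most $2\lambda(\pi)$.
Its trace is at most $(\dim\sigma_a)^{1/2}$, so its invariant part has squared norm at most $1/2$.
Thus some non-trivial constituent $\sigma$ has $\lambda(\sigma)\le4\lambda(\pi)$ and $m(\sigma)\le2m$, against the choice of $c_1$.
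We conclude that $\dim\sigma_a>(\dim\sigma_1)/2$.
By Weyl's dimension formula, $m_a(\pi)\ge\kappa m$ for large $m$, where $\kappa>0$ depends only on $G$.

By \eqref{eq_wave}, we have $\EE(|f_\pi|)\le\lambda(\pi)$ and $\|\nabla|f_\pi|\|_2\le Ce^{m/2}$.
Apply \eqref{eq_Poincare} with $1+R=e^{3m/4}$.
The minimality of $m$ gives
\[
1-\|f_\pi\|_1^2=\Var(|f_\pi|)\le(3/4)^A+Ce^{-m/2}<0.9.
\]
Hence Proposition \ref{pr_lower} applies.

Fix $\e>0$ with $1-A+3\e<1/(D+1)$, and put
\[
E=C_0m^{1-A+\e},\qquad h=\lceil m^{1-A+2\e}\rceil,\qquad n=\lceil m^{1-A+3\e}\rceil.
\]
Proposition \ref{pr_Bessel} yields $\Pi$ and $\psi$, with $\EE(\psi)\to0$ as $m\to\infty$.
Take $b_1,b_2$ from Proposition \ref{pr_dioph} for the length $2n$.
Since $n^{D+1}=o(m)$, we can use \eqref{eq_Bessel} for the set of reduced words of length at most $n$ in $b_1,b_2$.
Let $T$ be the average of the four operators $\Pi(b_i)^{\pm1}$.
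The $n$th step of the simple random walk on the free group of rank two has $\ell^2$-norm at most $(\sqrt3/2)^n$ \cite{Kes}, so
\[
\|T^n\psi\|\le e^{Ch\log^2m}(\sqrt3/2)^n.
\]
But $\|T\psi\|\ge0.9\|\psi\|$ for large $m$, and $T$ is selfadjoint, so $\|T^n\psi\|\ge0.9^n/2$ by Jensen's inequality.
As $h\log^2m=o(n)$ and $\sqrt3/2<0.9$, this is a contradiction.
\end{proof}

\subsection{Lowering the frequency}

We prove Proposition \ref{pr_lower}.
Let $\pi$ be irreducible with highest weight $\zeta$, and abbreviate $f=f_\pi$ and $N_a=N_a(\pi)$.
Given $y_1,\ldots,y_p\in G$, form the vector valued function $F=p^{-1/2}(R_{y_i}f)_{i\le p}$ and the matrix valued function $\Psi=\Theta(F)$.

\begin{lem}\label{lm_Psi}
We have $\|\Psi\|_2=1$, $\EE(\Psi)\le2\lambda(\pi)$ and
\[
\sum_{i,i'}\delta_a(\Psi_{ii'},y_i\zeta-y_{i'}\zeta)^2\le CN_a,
\]
where $C$ depends only on $G$.
\end{lem}
\begin{proof}
The first two claims follow from \eqref{eq_AY} and \eqref{eq_wave}.
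For $X\in\fg_a$, let $U_t$ be the diagonal matrix with entries $\exp(-\sqrt{-1}\,t\langle X,y_i\zeta\rangle)$.
Then
\[
U_t\Psi(x\exp tX)U_t^*=\Theta(U_tF(x\exp tX)).
\]
Differentiate at $t=0$, and use \eqref{eq_AY} and \eqref{eq_wave} again.
\end{proof}

Let $Q_{a,R}$ be the projection of $L^2(G)$ onto the closed span of the matrix coefficients of those $\sigma$ with $N_a(\sigma)\le R$.
It commutes with left and right translations.
For every $\psi$ and $\eta$, we have
\begin{align}
\|\psi-Q_{a,R}\psi\|_2&\le(|\eta_a|\|\psi\|_2+\delta_a(\psi,\eta))/R,\label{eq_up}\\
\|Q_{a,R}\psi\|_2&\le2\delta_a(\psi,\eta)/|\eta_a|\qquad\text{if }0<R\le|\eta_a|/2.\label{eq_down}
\end{align}
The first bound comes from \eqref{eq_Casimir}.
For the second, note that $X=\eta_a/|\eta_a|$ has norm at most $R$ on the range of $Q_{a,R}$.

Choose unit vectors $X_a\in\fg_a$ with $|[X_a,\zeta]|\ge cN_a$.
Then
\be\label{eq_move}
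|\exp(\tau X_a)\zeta-\zeta|\asymp|\tau|N_a\qquad\text{for }|\tau|\le c.
\ee
The next lemma will be iterated about $\log m$ times, so the constant $2$ in it matters.

\begin{lem}\label{lm_half}
For each $\e>0$ there is $C_\e$ such that the following holds.
If $N_a\ge C_\e$ for all $a$, then there is an irreducible $\sigma$ with $\lambda(\sigma)\le2^{1+\e}\lambda(\pi)$ and $|m_a(\sigma)-m_a(\pi)/2|\le C_\e$ for all $a$.
\end{lem}
\begin{proof}
Let $M$ be a large integer and $z_a=\exp(MN_a^{-1/2}X_a)$.
Define $F$ and $\Psi$ from the elements $y_I=z_1^{I_1}\cdots z_s^{I_s}$, where $I\in\{1,\ldots,2M\}^s$.
Put $Q_a^\pm=Q_{a,M^{\pm3}\sqrt{N_a}}$.
We claim that
\be\label{eq_claim}
\|\Psi-Q_a^+\Psi\|_2^2+\|Q_a^-\Psi\|_2^2\le C/M
\ee
for all $a$, with $C$ depending only on $G$.
Granting this, $\prod_a(Q_a^+-Q_a^-)\Psi$ has squared norm $1-O(1/M)$ and energy at most $2\lambda(\pi)$.
If $M$ is large in terms of $\e$, then one of its irreducible components gives $\sigma$.

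By \eqref{eq_move}, the $a$th component of $y_I\zeta-y_{I'}\zeta$ has length $\asymp M|I_a-I'_a|\sqrt{N_a}$.
So \eqref{eq_up} and Lemma \ref{lm_Psi} bound the first term in \eqref{eq_claim} by $CM^{-2}$.
By \eqref{eq_down}, the entries with $I_a\ne I'_a$ contribute at most $CM^{-2}$ to the second term.

It remains to treat the blocks $\Psi^{(i)}$ formed by the entries with $I_a=I'_a=i$, where $1\le i\le2M$.
Let $B=M^{-1}\sum_{j=0}^{M-1}R_{z_a^j}$.
On the range of $Q_a^-$ we have $\|B-1\|\le1/M$, hence $\|Q_a^-\Psi^{(i)}\|_2\le2\|B\Psi^{(i)}\|_2$.

Extend the definition of $F_I$ to all integers $I_a$, and put $w_i=\sum_{I:I_a=i}|F_I|^2$.
Then $\int w_i=1/(2M)$ and $w_i(xz_a^j)=w_{i+j}(x)$.
Also $\|\Psi^{(i)}\|_\HS=w_i/|F|$ pointwise.
Therefore
\[
\|B\Psi^{(i)}\|_\HS\le\frac1M\sum_{j=0}^{M-1}\frac{w_{i+j}}{(w_{1+j}+\dots+w_{2M+j})^{1/2}},
\]
with the convention $0/0=0$.
The sum in the denominator includes $w_{i+j},\ldots,w_{i+M-1}$ if $i\le M$, and it includes $w_i,\ldots,w_{i+j}$ if $i>M$.
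For non-negative numbers, $\sum_jt_j(t_0+\dots+t_j)^{-1/2}\le2(\sum_jt_j)^{1/2}$.
In both cases this gives
\[
\|B\Psi^{(i)}\|_\HS\le\frac2M(w_i+\dots+w_{i+M-1})^{1/2}.
\]
Thus $\|B\Psi^{(i)}\|_2^2\le2/M^2$, and the $2M$ blocks contribute at most $16/M$ to \eqref{eq_claim}.
\end{proof}

\begin{lem}\label{lm_between}
Suppose that $\|f\|_1\ge1/4$ and $N_a\ge C$ for all $a$.
Then for each $1/2\le t\le1$, there is an irreducible $\sigma$ with $\lambda(\sigma)\le C\lambda(\pi)$ and $|m_a(\sigma)-tm_a(\pi)|\le C$ for all $a$.
\end{lem}
\begin{proof}
Let $M$ be a large constant.
Let $\tau_a$ be the point of $[MN_a^{-1/2},1/M]$ nearest to $N_a^{t-1}$, and put $z=\exp(\sum_a\tau_aX_a)$.
The set $\Omega=\{|f|\ge1/8\}$ has measure at least $1/64$.
Applying inclusion--exclusion to $128$ of its translates, we find $1\le i<128$ such that $\Omega\cap\Omega z^{-i}$ has measure at least $2^{-13}$.

Define $\Psi$ from $y_1=z^i$ and $y_2=1$.
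Since $|\Psi_{12}|\ge\frac12\min\{|R_{y_1}f|,|f|\}$, the norm $\|\Psi_{12}\|_2$ is bounded below by an absolute constant.
The vector $\eta=y_1\zeta-\zeta$ satisfies $|\eta_a|\asymp\tau_aN_a\ge M\sqrt{N_a}$.
By Lemma \ref{lm_Psi}, \eqref{eq_up} and \eqref{eq_down}, the part of $\Psi_{12}$ outside the range $|\eta_a|/2<N_a(\sigma)\le M|\eta_a|$ has norm $O(1/M)$.
We fix $M$ large and finish as in the previous proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_lower}]
Write $j=2^{-i}tm$ with an integer $i\ge0$ and $1/2\le t\le1$.
Apply Lemma \ref{lm_between} once, and then Lemma \ref{lm_half} $i$ times.
Each step halves the previous error in $m_a$ and adds at most $C_\e$, so the error stays bounded.
In particular, all the $m_a$ stay above $\kappa j-C$, and the lemmata apply if $C_0$ is large.
The energy is multiplied by at most $C2^{(1+\e)i}\le C(m/j)^{1+\e}$.
\end{proof}

\subsection{Almost orthogonal translates}

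We prove Proposition \ref{pr_Bessel}, whose hypotheses are assumed throughout.
The plan is to build a vector $\Phi$ such that most digits of an unknown $x\in G$ can be read off from $\Pi(x)\Phi$.

For $j\ge0$, put $r_a(j)=e^{jm_a/m}$ and $|X|_j^2=\sum_ar_a(j)^2|X_a|^2$, where $X_a$ is now the $\fg_a$-component of $X\in\fg$.
Let $d_j$ be the corresponding bi-invariant metric on $G$.
Note that $d_{j+1}\le\exp(1)\,d_j$.

We say that a unit vector $\f$ in a representation $\pi$ {\em detects} the pair $(a,j)$ if there are a selfadjoint operator $T$ with $\|T\|\le1$ and a linear form $\ell$ on $\fg$, such that
\be\label{eq_detect}
|\langle T\pi(\exp X)\f,\pi(\exp X)\f\rangle-\langle T\f,\f\rangle-\ell(X)|\le K|X|_j^2
\ee
for all $X\in\fg$, and $\ell(X_0)=1$ for some $X_0\in\fg_a$ with $|X_0|_j\le K$.
The constant $K$ is fixed by the next lemma, which is an uncertainty principle.
Its proof uses Uhlmann's argument \cite{Uhl} in the manner of the information--disturbance tradeoff of quantum information theory; see \cite{KSW}.

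\begin{lem}\label{lm_uncertain}
If $K$ is a sufficiently large constant, then the following holds for all $a$ and all integers $j,j'\ge\log m$ with $j+j'\le m$.
Every unit vector in $\pi_{j+j'}$ detects $(a,j)$ or $(a,j')$.
\end{lem}
\begin{proof}
Write $\pi=\pi_{j+j'}$, let $\HH$ be its space, and suppose that $\f\in\HH$ detects neither pair.
By \eqref{eq_bands}, $N_b(\pi)\asymp r_b(j)r_b(j')$ for all $b$.
In each factor of $G$, the commutator of $u$ and $u'$ is within $C\dist(u,1)\dist(u',1)$ of $1$.
Hence
\be\label{eq_comm}
\|[\pi(u),\pi(u')]\|\le Cd_j(u,1)d_{j'}(u',1)\qquad(u,u'\in G),
\ee
where $[T,T']=TT'-T'T$.

Let $0<\delta<1$.
Take a smooth, conjugation invariant probability density $p$ on $G$, supported in $\{d_j(u,1)\le\delta\}$, with $\|X^2p\|_1\le C_1\delta^{-2}|X|_j^2$ for all $X\in\fg$.
A product of radial bump functions will do, with a constant $C_1\ge1$ depending only on $G$.
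We set $K=C_1\delta^{-2}$ and
\[
\rho=\int p(u)\,\pi(u)\f\f^*\pi(u)^{-1}du.
\]
For a selfadjoint contraction $T_0$, let $T=\int p(u)\pi(u)^{-1}T_0\pi(u)du$.
Then
\[
\langle T\pi(y)\f,\pi(y)\f\rangle=\int p(uy^{-1})\langle T_0\pi(u)\f,\pi(u)\f\rangle du=\Tr(T_0\pi(y)\rho\pi(y)^{-1}).
\]
Thus \eqref{eq_detect} holds with $\ell(X)=\Tr(T_0[\pi(X),\rho])$.
As $\f$ does not detect $(a,j)$, the trace norm of $[\pi(X),\rho]$ is at most $\delta^2|X|_j$ for all $X\in\fg_a$.
Now fix $y\in G_a$ with $d_j(y,1)\le1$, and put $\rho_y=\pi(y)\rho\pi(y)^{-1}$.
Integrating along a one parameter subgroup and using the Powers--St{\o}rmer inequality \cite{PS}, we get
\be\label{eq_PS}
\|\rho_y^{1/2}-\rho^{1/2}\|_\HS^2\le\Tr|\rho_y-\rho|\le\delta^2.
\ee

Define an isometry $V:\HH\to L^2(G;\HH)$ by $(Vv)(u)=p(u)^{1/2}\pi(u)v$.
We view elements of $L^2(G;\HH)$ as Hilbert--Schmidt operators from $L^2(G)$ to $\HH$.
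The polar decompositions of $V\f$ and $V\pi(y)\f$ are then $\rho^{1/2}U$ and $\rho_y^{1/2}U_y$, with partial isometries $U$ and $U_y$.
Let $\Lambda$ be multiplication by $U^*U_y$ from the right, so that $\Lambda V\f=\rho^{1/2}U_y$.
By \eqref{eq_PS}, the contraction $B=V^*\Lambda V$ satisfies
\[
\|B\f-\pi(y)\f\|\le\delta.
\]
Suppose that an operator $T$ on $\HH$ satisfies $\|[\pi(u),T]\|\le\eta$ for all $u\in\supp p$.
Then $\|VT-TV\|\le\eta$, and the same holds for $T^*$.
Since $\Lambda$ commutes with $T$, it follows that $\|[B,T]\|\le2\eta$.

Fix $y'\in G_a$ with $d_{j'}(y',1)\le1$, and construct $B'$ from $j'$ and $y'$ in the same way.
By \eqref{eq_comm} and the last remark, $\|[B,\pi(u')]\|\le C\delta$ whenever $d_{j'}(u',1)\le1$.
The same remark for $B'$ now shows that $[B',B]$ and $[B',\pi(y)]$ also have norm $O(\delta)$.
Up to errors $O(\delta)$, we therefore have
\[
\pi(yy')\f\approx\pi(y)B'\f\approx B'\pi(y)\f\approx B'B\f\approx BB'\f\approx B\pi(y')\f\approx\pi(y')B\f\approx\pi(y'y)\f.
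\]

Brackets span $\fg_a$, so by \eqref{eq_Casimir} there are unit vectors $X,X'\in\fg_a$ with $\|\pi([X,X'])\f\|\ge cN_a(\pi)$.
Take $y=\exp(\tau X/r_a(j))$ and $y'=\exp(\tau X'/r_a(j'))$ with $0<\tau\le1$.
Then
\[
(y'y)^{-1}yy'=\exp\Big(\frac{\tau^2([X,X']+O(\tau))}{r_a(j)r_a(j')}\Big)
\]
in $G_a$, and so $\|\pi(yy')\f-\pi(y'y)\f\|\ge c\tau^2-C\tau^3$.
We get a contradiction by choosing first $\tau$ and then $\delta$ small.
\end{proof}

\begin{lem}\label{lm_greedy}
There is a finite family $\mathcal F$ of unit vectors with $\sum_{\f\in\mathcal F}\EE(\f)\le C(E/h)\log m$, such that all but $Ch\log m$ integers $0\le j\le m/4$ are {\em good}, in the sense that each of the pairs $(1,j),\ldots,(s,j)$ is detected by a member of $\mathcal F$.
\end{lem}
\begin{proof}
Fix $a$ and a number $J=2^ih\le m/4$ with $i\ge0$.
We select vectors one at a time.
Let $\mathcal S$ be the set of integers $j\in[J,2J)$ for which $(a,j)$ is not yet detected.
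There is an integer $j''\in[2J,4J)$ with $|\mathcal S\cap(j''-\mathcal S)|\ge|\mathcal S|^2/(2J)$.
Select a unit vector in $\pi_{j''}$ of energy at most $E/(2J)$.
By Lemma \ref{lm_uncertain}, this removes at least $|\mathcal S|^2/(4J)$ elements from $\mathcal S$, so $1/|\mathcal S|$ grows by at least $1/(4J)$.
After at most $4J/h$ selections we have $|\mathcal S|\le h$, and the total energy is at most $2E/h$.
Do this for all $a$ and $J$.
\end{proof}

The ideals $\fg_a$ are absolutely irreducible and pairwise non-isomorphic $G$-modules.
By Burnside's theorem, there is a finite set $\Sigma$ of words in $g$ such that the maps $\Ad(w)^{-1}$, $w\in\Sigma$, span $\bigoplus_a\End(\fg_a)$.
The same words work, with uniform bounds, for all $g$ in our neighborhood.
Let $\Phi_0$ be the tensor product of the translates of all $\f\in\mathcal F$ by all $w\in\Sigma$, and let $\Pi_0$ be the representation containing it.

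It is convenient to use the following language.
A {\em measurement} is a finite family of mutually orthogonal projections $P_\omega$ with sum $1$.
Performed on a unit vector $v$, it has outcome $\omega$ with probability $\|P_\omega v\|^2$.
For example, the spectral projections of a selfadjoint operator $T$ give an outcome with mean $\langle Tv,v\rangle$.
We can perform measurements on the factors of a tensor product one after another, choosing each in terms of the earlier outcomes, and report any function of the outcomes.
This is again a measurement, and on a product vector the probabilities multiply.
As in Kitaev's phase estimation \cite{Kit}, we determine $x$ one digit at a time.

\begin{lem}\label{lm_digit}
There are a constant $0<\delta<1$ and an integer $t\le C\log m$ with the following property.
For each good $j$ and each $y\in G$, there is a measurement with outcomes $y'\in G$ such that, if it is performed on $(\Pi_0(x)\Phi_0)^{\otimes t}$ and $d_j(x,y)\le\delta$, then $d_{j+1}(x,y')\le\delta$ with probability at least $1-m^{-10}$.
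\end{lem}
\begin{proof}
By translation, we may assume $y=1$ and $x=\exp X$ with $|X|_j\le\delta$.
Take a $|\cdot|_j$-orthonormal basis of $\fg$ made of bases of the $\fg_a$, and let $\ell'$ be a coordinate belonging to $\fg_a$.
Let $\f\in\mathcal F$ detect $(a,j)$, with data $\pi,T,\ell,X_0$.
The map $X\mapsto\ell'(X)X_0$ lies in $\End(\fg_a)$ and has norm at most $K$.
So it equals $\sum_{w\in\Sigma}b_w\Ad(w)^{-1}$ with real $b_w=O(1)$.
Put
\[
T'=\sum_{w\in\Sigma}b_w\big(\pi(w)T\pi(w)^{-1}-\langle T\f,\f\rangle\big),
\]
where the $w$th term acts on the tensor factor that holds $\pi(w)\f$.
Then $\|T'\|\le C$, and \eqref{eq_detect} gives $\langle T'\Pi_0(x)\Phi_0,\Pi_0(x)\Phi_0\rangle=\ell'(X)+O(\delta^2)$.

For each coordinate, measure $T'$ on $\lceil C\delta^{-4}\log m\rceil$ copies and average the outcomes.
By Hoeffding's inequality, this gives $X'\in\fg$ with $|X'-X|_j\le C\delta^2$, with probability at least $1-m^{-10}$.
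The exponential map of a bi-invariant metric is $1$-Lipschitz.
So $y'=\exp X'$ is as required if $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_Bessel}]
Let $L=\lceil10\kappa^{-1}\log m\rceil$ and $p=\lfloor m/(4L)\rfloor-1$.
Put $\QQ_0=\{G\}$.
For $1\le i\le p$, choose a finite Borel partition $\QQ_i$ of $G$, writing $\QQ_i(x)$ for the cell of $x$, such that:
\begin{itemize}
\item the cells have $d_{iL}$-diameter at most $\delta$;
\item each cell of $\QQ_{i-1}$ meets at most $e^{CL}$ cells of $\QQ_i$;
\item outside a set of $x$ of measure $Cm^{-10}$, the closed $d_{(i+1)L}$-ball of radius $\delta$ about $x$ lies in $\QQ_i(x)$.
\end{itemize}
To do so, embed each $G_a$ in a Euclidean space, and cut it by a randomly shifted grid of mesh $c\delta/r_a(iL)$.
The last property holds on average, because $r_a(L)\ge m^{10}$.

Let $\Phi=\Phi_0^{\otimes2Lt}\otimes\overline{\Phi_0}^{\otimes2Lt}$, and let $\Pi$ be the representation containing it.
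The coefficient $\langle\Pi(x)\Phi,\Phi\rangle$ is the product of the numbers $|z|^2$, where $z$ runs over the corresponding coefficients of the factors of $\Phi_0^{\otimes2Lt}$.
We have $1-\prod|z|^2\le\sum(2-2\operatorname{Re}z)$.
Translation by $w\in\Sigma$ multiplies energy by at most $C$.
Hence $\EE(\Phi)\le C(E/h)\log^3m$.

Call $i$ {\em regular} if $i\ge2$ and all $(i-1)L\le j<(i+1)L$ are good.
At most $Ch\log m$ indices $1\le i\le p$ are irregular.
We define projections $P_{Q,Q'}$ for $Q\in\QQ_{i-1}$ and $Q'\in\QQ_i$.
If $i$ is irregular, let $P_{Q,Q'}$ be $1$ when $Q$ meets $Q'$, and $0$ otherwise.
If $i$ is regular, let $(P_{Q,Q'})_{Q'}$ be the following measurement.
Starting from a fixed point of $Q$, apply Lemma \ref{lm_digit} for $j=(i-1)L,\ldots,(i+1)L-1$, each time to $t$ new factors, and report the cell of $\QQ_i$ containing the last outcome.

Write $P_i(x)=P_{\QQ_{i-1}(x),\QQ_i(x)}$.
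By Lemma \ref{lm_digit} and the properties of the partitions,
\[
\int\|P_i(x)\Pi(x)\Phi-\Pi(x)\Phi\|^2dx\le CLm^{-10}\le m^{-8}
\]
for all $i$.
Put $B(x)=P_1(x)\cdots P_p(x)$ and
\[
\psi=\int\Pi(x)^{-1}B(x)\Pi(x)\Phi\,dx.
\]
Since $B-1=\sum_iP_1\cdots P_{i-1}(P_i-1)$, we get $\|\psi-\Phi\|\le m^{-3}$.
This gives the bounds on $\|\psi\|$ and $\EE(\psi)$.

Let $W$ be as in the proposition, and let $v$ be any vector.
The substitution $x=yw$ gives $\Pi(w)\psi=\int\Pi(y)^{-1}B(yw)\Pi(yw)\Phi\,dy$, whence
\[
\sum_{w\in W}|\langle\Pi(w)\psi,v\rangle|^2\le\int\sum_{w\in W}\|B(yw)^*\Pi(y)v\|^2dy.
\]
As $pL>m/5$, the points $yw$ lie in distinct cells of $\QQ_p$.
So the integrand is at most
\[
\sum_{Q_1,\ldots,Q_p}\|P_{Q_{p-1},Q_p}\cdots P_{G,Q_1}\Pi(y)v\|^2.
\]
Sum over $Q_p$, then over $Q_{p-1}$, and so on.
A regular index contributes the factor $1$, and an irregular one at most $e^{CL}$.
The total is at most $e^{Ch\log^2m}\|v\|^2$, and \eqref{eq_Bessel} follows by duality.
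\end{proof}

\subsection{The Diophantine estimate}

With an unspecified exponent in place of $D+1$, Proposition \ref{pr_dioph} is due to Breuillard \cite[Corollary 1.9]{Bre}.
We follow his method, taking care to work on a variety of small dimension.
It rests on two results.
The first is his strong Tits alternative \cite[Theorem 1.1]{Bre}, whose arithmetic part is \cite{Bre-height}.

\begin{thma}
For each $q$ there is $C_q$ such that, if two elements of ${\rm GL}_q(\C)$ generate a group that is not virtually solvable, then two words of length at most $C_q$ in them freely generate a free group.
\end{thma}

The second is the arithmetic Nullstellensatz of D'Andrea, Krick and Sombra.
We need only the following consequence of the case $g=1$ of \cite[Theorem 0.2]{DKS}.

\begin{thmb}
Let $V\subset\C^N$ be an affine variety of pure dimension $r$ defined over $\Q$.
Let $F_1,\ldots,F_t$ be integer polynomials of degree at most $n$, with coefficients bounded by $e^n$ and with no common zero on $V$.
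Then there are integer polynomials $F'_i$ of degree at most $Cn^{r+1}$, with coefficients bounded by $\exp(Cn^{r+1})$, such that $\sum F_iF'_i$ is identically equal to a non-zero integer on $V$.
Here $C$ depends only on $V$ and $t$.
\end{thmb}

\begin{proof}[Proof of Proposition \ref{pr_dioph}]
We may replace $G$ by the adjoint group of $G_1$.
Let $q=\dim G$.
In a Chevalley basis, the complexification ${\bf G}\subset{\rm SL}_q(\C)$ is defined over $\Q$.
Let ${\bf X}$ be the Zariski closure of the set of pairs $(x,yxy^{-1})$ in ${\bf G}^2$.
It is defined over $\Q$, and $\dim{\bf X}\le q+D$, since conjugacy classes have dimension at most $D$.

Some pair $p_1=(x,yxy^{-1})$ with $x,y\in G$ generates a dense subgroup of $G$.
Indeed, let $x$ generate a dense subgroup of a maximal torus with Lie algebra $\mathfrak t$, and choose $y$ so that $\Ad(y)\mathfrak t$ contains a vector with non-zero component in every root space.

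By theorems of Mal'cev and Platonov (see \cite{Weh}), every virtually solvable subgroup of ${\rm GL}_q(\C)$ has a triangularizable subgroup of index bounded in terms of $q$.
So these groups satisfy a common law, namely a solvability law evaluated at fixed powers of the letters.
This law fails in $G$, which is not solvable and whose power maps are onto.
Hence it fails in the dense subgroup generated by $p_1$.
We obtain a word $w_0$ in two letters such that $w_0(p_1)\ne1$, while $w_0(p)=1$ for all pairs $p$ generating a virtually solvable group.

By density, we can approximate $x$ and $y$ by words in the generators.
This gives a pair of words $p(g)\in{\bf X}$, whose value $p_0$ at the given tuple satisfies $w_0(p_0)\neq1$ and has no common fixed vector in $\fg\setminus\{0\}$.
The map $u\mapsto up_0u^{-1}$ on ${\bf G}$ is then an immersion.
Choose $q$ of the $2q^2$ matrix entries, forming a map $\Lambda$ to $\C^q$, such that the Jacobian $J(p)$ of $u\mapsto\Lambda(upu^{-1})$ at $u=1$ is non-zero for $p=p_0$.
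Let $F(p)$ be an entry of $w_0(p)-1$ with $F(p_0)\ne0$.
Both $J$ and $F$ are rational polynomials.
Fix $z\in\Q(i)^q$ close to $\Lambda(p_0)$, and put
\[
V=\{(p,\tau)\in{\bf X}\times\C:\Lambda(p)\in\{z,\bar z\},\ \tau J(p)F(p)=1\}.
\]
This variety is defined over $\Q$.
Since $J\ne0$ on $V$, the map $(u,p,\tau)\mapsto u^{-1}pu$ from ${\bf G}\times V$ to ${\bf X}$ has discrete fibres.
Therefore $\dim V\le D$.
By the inverse function theorem, for all $g$ near the given tuple, a conjugate of $p(g)$ by an element near $1$ gives a point in a fixed compact subset of $V$.

Suppose that for each pair $b_1,b_2$ of words of length at most $C_q$ in two letters, there is a non-trivial reduced word $w$ of length at most $n$, such that $w(b_1,b_2)$ evaluated at $p(g)$ is within $\eta$ of $1$.
The entries of the matrices $w(b_1,b_2)(p)-1$ form a bounded number of integer polynomials in $p$, of degree $O(n)$ and with coefficients $e^{O(n)}$.
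By Theorem A, they have no common zero on $V$.
Apply Theorem B to the equidimensional parts of $V$, and evaluate at the point found above.
This gives $1\le\exp(Cn^{D+1})\eta$, as required.
\end{proof}

\section{Estimates for high frequencies}\label{sc_high}

We return to the setting of Theorem \ref{th_main}.
Fix $D/(D+1)<A<1$ and put $\beta_0=1/(A+1)$.
Our aim in this section is the following decay estimate.

\begin{prp}\label{pr_high}
Let $l\ge1$ and $|\xi|\le\exp(l^{\beta_0})$.
Let $\f$ be a Lipschitz function on $H$ with $\|\f\|_2\le b$ and $\|\nabla\f\|_2\le b\exp(3l^{\beta_0})$.
Then for all $0\le j\le l$,
\[
\|S_\xi^j\f\|_2\le Cb\exp\big(-cj\min\{|\xi|^2,l^{\beta_0-1}\}\big).
\]
\end{prp}

Formula \eqref{eq_rho} also defines a representation of $\R^d\rtimes G$ on $L^2(G)$.
For a tuple $g$ in this group, let $\EE_\xi(\f)=\sum_i\|\rho_\xi(g_i)\f-\f\|_2^2$.
The proposition follows from the next lemma, which transfers Theorem \ref{th_gap} to isometries with the same power of the logarithm.

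\begin{lem}\label{lm_transfer}
Every admissible tuple has a neighborhood in $(\R^d\rtimes G)^k$, on which
\be\label{eq_transfer}
\EE_\xi(\f)\ge c\min\{|\xi|^2,\log^{-A}R\}\big(\|\f\|_2^2-R^{-2}\|\nabla\f\|_2^2\big)
\ee
for all $\xi\in\R^d$, $R\ge3$ and all Lipschitz functions $\f$ on $G$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{pr_high}]
Inequality \eqref{eq_transfer} holds for functions on $H$ as well.
To see this, apply it to $x\mapsto\f(x\theta)$ with the frequency $\theta\xi$, and integrate over $\theta\in H$, using that $H$ preserves the Killing form.

Let $q$, $\g$ and $w_i$ be as in Lemma \ref{lm_gen}.
For every $\psi\in L^2(H)$,
\[
\|\psi\|_2^2-\|S_\xi^q\psi\|_2^2=\frac12\int\|\rho_\xi(\g_1)\psi-\psi\|_2^2\,d\mu_q(\g_1).
\]
Fix small neighborhoods of the entries of $\g$.
Each has positive measure, so it contains a point of $\supp\mu_q$ at which the integrand is at most a constant times the integral.
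We evaluate the words $w_i$ at these points and apply \eqref{eq_transfer}.
The result is
\be\label{eq_step}
\|S_\xi^q\psi\|_2\le\big(1-c\min\{|\xi|^2,\log^{-A}R\}\big)\|\psi\|_2
\quad\text{if }\|\nabla\psi\|_2\le\tfrac R2\|\psi\|_2.
\ee

Differentiating \eqref{eq_rho} gives $\|\nabla S_\xi\psi\|_2\le\|\nabla\psi\|_2+C|\xi|\|\psi\|_2$.
Thus $\|\nabla S_\xi^i\f\|_2\le Cb\exp(3l^{\beta_0})$ for all $i\le l$.
If $\|S_\xi^j\f\|_2\le b\exp(-l^{\beta_0})$, there is nothing to prove.
Otherwise, \eqref{eq_step} applies to all $S_\xi^i\f$ with $i\le j$, with $R=C\exp(4l^{\beta_0})$.
Since $A\beta_0=1-\beta_0$, the claim follows by iteration.
\end{proof}

The idea of multiplying one almost invariant function by the conjugate of another, in order to reach a small frequency, comes from \cite{LV,BI}.

\begin{proof}[Proof of Lemma \ref{lm_transfer}]
Write $v_i=v(g_i)$ and $\theta_i=\theta(g_i)$.
For a unit vector $\omega\in\R^d$, let $P_\omega=\int_G(x\omega)(x\omega)^Tdx$.
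This matrix is symmetric, has trace $1$ and commutes with $G$.
We first show that
\be\label{eq_cocycle}
\max_i|P_\omega v_i-\theta_iz+z|\ge c
\ee
for all $\omega$, all $z\in\R^d$ and all $g$ near the admissible tuple.
By $(R)$, $\max_i|\theta_iz-z|\ge c|z|$, so only bounded $z$ matter.
By compactness, it is enough to exclude that the left side vanishes for the admissible tuple itself.
If it does, then the component of $z$ in $\ker P_\omega$ is fixed by $G$, hence zero.
Then $\{x:P_\omega x=-z\}$ is a proper invariant affine subspace, a contradiction.

We may assume that $\xi\ne0$, $\|\f\|_2=1$ and $\|\nabla\f\|_2\le R$.
Let $\delta>0$ be small, and put $t=\min\{|\xi|,\delta\log^{-A/2}R\}$.
It is enough to derive a contradiction from $\EE_\xi(\f)\le\delta^2t^2$.
The constants below do not depend on $\delta$.
Theorem \ref{th_gap} and \eqref{eq_Poincare}, with $R/\delta$ in place of $R$, show that
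\be\label{eq_flat}
\EE_0(\psi)=O(t^2)\text{ and }\|\nabla\psi\|_2\le2R\quad\Longrightarrow\quad\Var(\psi)=O(\delta).
\ee
This applies to $|\f|$, hence $\||\f|-1\|_2=O(\sqrt\delta)$.

By $(R)$, the average of $y\xi$ over $y\in G$ is $0$.
As $G$ is connected, there is $y$ such that $\eta=y\xi-\xi$ has length $t$.
Let
\[
\psi=\frac{R_y\f\cdot\overline\f}{(|R_y\f|^2+|\f|^2)^{1/2}},
\]
an off-diagonal entry of $\Theta$ applied to the column vector $(R_y\f,\f)$.
We have $\EE_{y\xi}(R_y\f)=\EE_\xi(\f)$, so \eqref{eq_AY} yields
\[
\EE_\eta(\psi)\le4\delta^2t^2,\qquad\|\nabla\psi\|_2\le2R,\qquad\||\psi|-2^{-1/2}\|_2=O(\sqrt\delta).
\]
Since $\|\rho_\eta(g_i)-\rho_0(g_i)\|=O(t)$, we can apply \eqref{eq_flat} to $\psi$.
Thus $\|\psi-b\|_2=O(\sqrt\delta)$ for a constant $b$ with $1/2\le|b|\le1$.

Put $\omega=\eta/t$ and $z=\int\psi(x)\,x\omega\,dx\in\C^d$.
Expanding the character in \eqref{eq_rho} to first order, we find
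\[
\int(\rho_\eta(g_i)\psi-\psi)(x)\,x\omega\,dx=\theta_iz-z-2\pi\sqrt{-1}\,tbP_\omega v_i+O(t\sqrt\delta).
\]
The left side is $O(\delta t)$.
Divide by $2\pi\sqrt{-1}\,tb$ and take real parts.
For small $\delta$, the result contradicts \eqref{eq_cocycle}.
\end{proof}

\section{Estimates for low frequencies}\label{sc_low}

We move the origin to the point $y_0$ of Lemma \ref{lm_origin}, so that $\int v(\g)d\mu(\g)=0$.
This affects only the constants in \eqref{eq_main}.
As in \cite{Tut,Var}, the following estimate comes from Taylor expansion.
We arrange the calculation around an approximate eigenfunction of $S$.

\begin{prp}\label{pr_low}
There are a positive definite quadratic form $\Delta_2$ and a real cubic form $\Delta_3$, both $H$-invariant, such that for $|\xi|^2\le l^{\beta_0-1}$,
\[
\|\wh\nu_l-e^{-l\Delta_2}(1+il\Delta_3)\|_\xi
\le C\big(l|\xi|^\alpha+(1+|x_0|^2)|\xi|^2\big)e^{-cl|\xi|^2}+C|x_0|e^{-cl}.
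\]
We have $\Delta_3=0$ if $\alpha\le3$ or $\mu$ is symmetric.
\end{prp}
\begin{proof}
For integers $0\le j\le\alpha$, define
\[
T_j\f(\xi)=\int\frac{(-2\pi i\langle\xi,v(\g)\rangle)^j}{j!}\f(\theta(\g)^{-1}\xi)d\mu(\g).
\]
Then $T_11=0$.
Let $M$ denote averaging over $H$.
A polynomial fixed by $T_0$ is $H$-invariant, so $1-T_0$ is invertible on the homogeneous polynomials of a given degree that are killed by $M$.

Put $\Delta_2=-MT_21$.
This form is non-negative.
Its null space is $H$-invariant and orthogonal to all $v(\g)$, $\g\in\supp\mu$, so it is trivial by $(I)$.
Let $p_2$ be a real quadratic form with $(1-T_0)p_2=T_21+\Delta_2$.
If $\alpha>3$, define the cubic forms $\Delta_3$ and $p_3$ by
\[
i\Delta_3=M(T_31+T_1p_2),\qquad(1-T_0)p_3=T_31+T_1p_2-i\Delta_3,\qquad Mp_3=0.
\]
If $\alpha\le3$, let $\Delta_3=p_3=0$.
Set $u=1+p_2+p_3$ and $\omega=\exp(-\Delta_2+i\Delta_3)$.
Taylor's theorem and the moment condition give
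\be\label{eq_eigen}
Su=\omega u+O(|\xi|^\alpha)\qquad\text{for }|\xi|\le1.
\ee
Note that $\omega$ is constant on orbits.
If $\mu$ is symmetric, then $\langle S_\xi u^\xi,u^\xi\rangle$ is real.
In that case $\operatorname{Im}\omega=O(|\xi|^\alpha)$ near $0$, which forces $\Delta_3=0$ when $\alpha>3$.

Now fix $\xi\ne0$ with $|\xi|^2\le l^{\beta_0-1}$.
Suppose that on the ball of radius $|\xi|$, a function $\f$ is bounded by $b$ and has Lipschitz constant $O(b|\xi|^{-4})$.
Then
\be\label{eq_decay}
\|S^j\f\|_\xi\le Cbe^{-cj|\xi|^2}\qquad(0\le j\le l).
\ee
This is trivial if $|\xi|\le l^{-1/2}$, and otherwise it follows from Proposition \ref{pr_high}.

Write $\wh\nu_0=1+\ell+\ell'$, where $\ell(\xi)=-2\pi i\langle\xi,x_0\rangle$.
Two telescoping sums give
\begin{align*}
\wh\nu_l-\omega^l&=\sum_{j<l}\omega^{l-1-j}S^j(Su-\omega u)+\omega^l(u-1)-S^l(u-1)+S^l\ell'\\
&\quad+\sum_{j<l}S^{l-1-j}(S-T_0)T_0^j\ell+T_0^l\ell.
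\end{align*}
By Lemma \ref{lm_origin}, the linear form $T_0^j\ell$ has norm $O(|x_0|e^{-cj})$.
We can apply \eqref{eq_decay} to the functions
\[
Su-\omega u,\qquad u-1,\qquad\ell',\qquad(S-T_0)T_0^j\ell,
\]
with $b$ of order $|\xi|^\alpha$, $|\xi|^2$, $|x_0|^2|\xi|^2$ and $|x_0|e^{-cj}|\xi|^2$, respectively.
As $|\omega|\le e^{-c|\xi|^2}$, this bounds $\|\wh\nu_l-\omega^l\|_\xi$ as claimed.
Finally,
\[
|\omega^l-e^{-l\Delta_2}(1+il\Delta_3)|\le Cl^2|\xi|^6e^{-l\Delta_2}\le Cl|\xi|^\alpha e^{-cl|\xi|^2}.\qedhere
\]
\end{proof}

\section{The main theorem}\label{sc_proof}

We now prove Theorem \ref{th_main}.
Choose $A$ so that $\beta<\beta_0$.
We may assume that $l$ is large, since $\|f\|_\infty\le C\|f\|_{W^{2,(d+1)/2}}$.

Let $Z$ be the Gaussian vector whose law has Fourier transform $e^{-\Delta_2}$.
There is an odd real polynomial $P$ of degree at most $3$, such that $P$ times the density of $Z$ has Fourier transform $i\Delta_3e^{-\Delta_2}$.
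It vanishes when $\Delta_3$ does, in particular in the three cases listed in the theorem.
By Plancherel's formula, the difference between $\E[f(Y_l)]$ and the main term of \eqref{eq_main} is
\[
\int\wh f(-\xi)\Phi_l(\xi)d\xi,\qquad\text{where }\Phi_l=\wh\nu_l-e^{-l\Delta_2}(1+il\Delta_3).
\]
Put $r=l^{(\beta_0-1)/2}$ and $R=\exp(2l^\beta)$.
On the ball $|\xi|\le R$ we use $|\wh f|\le\|f\|_1$.
Note also that over any $H$-invariant region, the integral of $|\Phi_l(\xi)|$ is at most that of $\|\Phi_l\|_\xi$.

Integrating Proposition \ref{pr_low}, we get
\[
\int_{|\xi|\le r}|\Phi_l|\,d\xi\le C\big(l^{-\frac{d+\alpha-2}{2}}+|x_0|^2l^{-\frac{d+2}{2}}\big).
\]

Next let $r<|\xi|\le R$.
If $|x_0|\le\exp(l^{\beta_0})$, then Proposition \ref{pr_high} applies to $\wh\nu_0^{\,\xi}$ with $b=O(1)$, and it gives $\|\Phi_l\|_\xi\le C\exp(-cl^{\beta_0})$.
The integral of $|\Phi_l|$ over this region is then at most $CR^d\exp(-cl^{\beta_0})\le Cl^{-(d+2)/2}$.
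If $|x_0|>\exp(l^{\beta_0})$, we use only $|\Phi_l|\le C$, and the integral is at most $CR^d\le C|x_0|^2l^{-(d+2)/2}$.

For the remaining frequencies, the Cauchy--Schwarz inequality gives
\[
\int_{|\xi|>R}|\wh f(-\xi)\Phi_l(\xi)|d\xi\le CR^{-1/2}\|f\|_{W^{2,(d+1)/2}}=Ce^{-l^\beta}\|f\|_{W^{2,(d+1)/2}}.
\]
The three estimates together prove the theorem.

\section{Necessity of the condition on the rotations}\label{sc_sharp}

It remains to prove Proposition \ref{pr_sharp}.
In the plane, rational angles confine the walk to polynomially many points, as noted in \cite{DH}.
We combine this obstruction with a Baire category argument.

Let $W\ne\{0\}$ be the space of vectors fixed by $G=[H^\circ,H^\circ]$.
It is $H$-invariant.
For a tuple in $(\R^d\rtimes H)^k$, consider the walk started from $0$ whose steps are chosen uniformly from the tuple.
Put $r_l=\exp(-\log^2l)$.
Let $U_l$ be the set of tuples for which $Y_l$ lies in some open ball of radius $r_l$ with probability greater than $r_l^{d-1/2}$.
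This set is open.

The identity component of $H/G$ is a torus, so $H/G$ has an increasing sequence of finite subgroups with dense union.
Hence the tuples whose rotation parts generate a finite subgroup of $H/G$ are dense.
Such a tuple acts on $\R^d/W^\perp$ through a finitely generated, virtually Abelian group.
Thus the projection of $Y_l$ to $W$ takes $O(l^C)$ values.
Since $|Y_l|=O(l)$, the range of $Y_l$ is covered by $O(l^{C+d}r_l^{1-d})$ open balls of radius $r_l$.
So the tuple lies in $U_l$ for all large $l$.
By Baire's theorem, a residual set of tuples lie in infinitely many $U_l$.

Take such a tuple and such an $l$.
Let $f\ge0$ be a bump function of radius $2r_l$ that equals $1$ on the ball in question.
Then $\E[f(Y_l)]>r_l^{d-1/2}$.
But $\|f\|_1=O(r_l^d)$ and $\|f\|_{W^{2,(d+1)/2}}=O(r_l^{-1/2})$, so the right side of \eqref{eq_main} is $O(r_l^d)$.
Therefore \eqref{eq_main} fails.

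Finally, let $k\ge2d+[H:H^\circ]$.
A residual set of pairs in $H^\circ$ generate a dense subgroup of $H^\circ$, so the tuples with rotation group $H$ form a non-meagre set.
If a tuple violates $(I)$, then $\langle g_i(x)-x,\omega\rangle=0$ for all $i$, for some point $x$ and some unit vector $\omega$.
These are $k$ independent conditions with only $2d-1$ parameters, so such tuples form a meagre set.
Hence there is a tuple with all the required properties.

\end{document}
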